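\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\CC{\mathbb C}
\def\ZZ{\mathbb Z}
\def\QQ{\mathbb Q}
\def\PP{\mathbf P}
\def\EE{\mathbb E}
\def\bS{\mathbb S}
\def\OO{\mathcal O}
\def\cR{\mathcal R}
\def\cU{\mathcal U}
\def\cA{\mathcal A}
\def\cH{\mathcal H}
\def\cI{\mathcal I}
\def\cK{\mathcal K}
\def\cM{\mathcal M}
\def\rr{\overline{\mathcal R}}
\def\mm{\overline{\mathcal M}}
\def\srr{\overline{\mathsf R}}
\def\sro{\mathsf R^{\circ}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[The Kodaira dimension of the moduli space of level curves]{Syzygies of projected torsion bundles and the Kodaira dimension of the moduli space of level $\ell$ curves}
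\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space $\cR_{g,\ell}$ of curves of genus $g$ with a line bundle of order $\ell$ is of general type for all $g\geq 8$ and all $\ell\geq 3$. In level $3$ this settles the open genera $9$, $10$ and $11$. The pluricanonical forms come from invariants of a Koszul determinant attached to the projections of a paracanonical curve to $\PP^6$. The borderline case $(g,\ell)=(8,3)$ is treated with the Szeg\H{o} kernels of spinor bundles.
\end{abstract}

\maketitle

Pluricanonical forms on moduli spaces of level curves are usually built from divisors along which a Koszul complex fails to be exact. Such a complex has Euler characteristic zero only in particular genera, and the most efficient divisors of this kind are missing in odd genus. Here we get around this by projecting the curve to a space of fixed dimension. The Koszul determinant becomes a form in the centre of projection, and its invariants give divisors in every genus.

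We work over $\CC$. Let $\cR_{g,\ell}$ be the moduli space of pairs $[C,\eta]$, where $C$ is a smooth curve of genus $g$ and $\eta$ is a line bundle of order $\ell$ on $C$.

\begin{theorem}\label{main}
The variety $\cR_{g,\ell}$ is of general type for all $g\geq 8$ and $\ell\geq 3$.
\end{theorem}

Chiodo, Eisenbud, Farkas and Schreyer \cite{CEFS} proved this for $\ell=3$ and $g\geq 12$, and showed that $\kappa(\cR_{11,3})\geq 19$. Bruns \cite{Br} added the case $(8,3)$. He noted that nothing was known about $\cR_{9,3}$ and $\cR_{10,3}$, and suggested that these spaces and $\cR_{11,3}$ should be of general type too. For $\ell=5$ and $\ell\geq 7$ there is a further difficulty: Chiodo and Farkas \cite{CF} found new non-canonical singularities on the compactification $\rr_{g,\ell}$. Some bound on the genus is necessary, since $\cR_{g,3}$ is unirational for $g\leq 4$, see \cite{BC}, \cite{BV}. We do not decide whether $8$ is the best bound; in particular the Kodaira dimension of $\cR_{7,3}$ remains open.

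\vskip 3pt
Fix an integer $k\not\equiv 0,-1 \bmod \ell$ and put
$$L:=K_C\otimes\eta,\qquad N:=L\otimes\eta^{k},\qquad V:=H^0(C,L).$$
For a base point free subspace $U\subset V$ of dimension $7$, let $M_U$ be the kernel of $U\otimes\OO_C\to L$. The bundle $\bigwedge^3M_U\otimes N$ has slope $g-1$. If $L$ is base point free, the determinant of cohomology therefore gives a form $\Psi_{C,\eta}$ on the Grassmannian $G(7,V)$, defined up to a scalar, which vanishes at such a $U$ exactly when $H^0(C,\bigwedge^3M_U\otimes N)\neq 0$. For $g=8$ this is the condition studied in \cite[Conjecture B]{CEFS}.

\begin{theorem}\label{semistable}
For $g\geq 8$ and a general $[C,\eta]\in\cR_{g,\ell}$, the form $\Psi_{C,\eta}$ is non-zero and semistable under $\SL(V)$.
\end{theorem}

Following Cornalba and Harris \cite{CH}, we turn semistability into an effective class. Each prime boundary divisor $\Delta$ of the stack $\srr_{g,\ell}$ of twisted level curves has an index $\alpha_\Delta\in[0,\frac12]$, see Section 1. Let $r_\Delta$ be its denominator and put $\delta_\Delta:=r_\Delta[\Delta]$, so that $\delta:=\sum\delta_\Delta$ is the pull-back of the boundary class of $\mm_g$. With $\{x\}$ denoting the fractional part, set
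$$\beta(x):=\tfrac12\{x\}(1-\{x\}),\qquad \theta_b:=\sum_\Delta\beta(b\alpha_\Delta)\,\delta_\Delta .$$
Let $\sro\subset\srr_{g,\ell}$ be the complement of the divisors of curves with an elliptic tail. Throughout, \emph{effective} refers to $\QQ$-divisors.

\begin{theorem}\label{class}
For $g\geq 8$ and $k\not\equiv 0,-1\bmod\ell$, the following class is effective on $\sro$:
$$\mathfrak D_k:=38\lambda-6\delta+2\theta_1+10\theta_k+10\theta_{k+1}.$$
\end{theorem}

This class does not depend on $g$. For $g=8$ it sharpens \cite[Theorem 0.7]{CEFS} along the ramified boundary; that such a sharpening is possible in level $3$ was observed in \cite{Br}. The singularities are handled by the next result, which builds on \cite{HM} and \cite{CF}.

\begin{theorem}\label{criterion}
Let $g\geq 8$. Suppose that a class $s\lambda-\sum b_\Delta\delta_\Delta$ is effective on $\sro$, with
$$s<13\qquad\text{and}\qquad b_\Delta\geq 1+\frac1{\min(r_\Delta,4)}\quad\text{for all boundary divisors of }\sro.$$
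Then $\cR_{g,\ell}$ is of general type.
\end{theorem}

These results give Theorem \ref{main} when $(g,\ell)\neq(8,3)$. The Brill--Noether and Petri divisors of \cite{EH} show that $\frac{22}3\lambda-\delta$ is effective on $\mm_g$ for $g\geq 8$, and that $\frac{36}5\lambda-\delta$ is effective for $g\geq 9$. For $\ell=3$ and $g\geq 9$ we have $\theta_2=\theta_1$ and $\beta(\frac13)=\frac19$, so Theorem \ref{criterion} applies to
$$\frac3{11}\mathfrak D_1+\frac4{11}\Bigl(\frac{36}5\lambda-\delta\Bigr)=\Bigl(13-\frac1{55}\Bigr)\lambda-2\delta+6\theta_1 .$$
For $\ell\geq4$ and $g\geq 8$ we use
$$\frac27\mathfrak D_2+\frac27\Bigl(\frac{22}3\lambda-\delta\Bigr)=\Bigl(13-\frac1{21}\Bigr)\lambda-\sum_\Delta\Bigl(2-\frac27f(\alpha_\Delta)\Bigr)\delta_\Delta ,$$
where $f(\alpha)=2\beta(\alpha)+10\beta(2\alpha)+10\beta(3\alpha)$. This function equals $26\alpha-66\alpha^2$ on $[0,\frac13]$ and $56\alpha-66\alpha^2-10$ on $[\frac13,\frac12]$. Hence $f(0)=0$, $f(\frac12)=\frac32$, $f(\frac13)=\frac43$ and $f\leq\frac{169}{66}<\frac{21}8$, and Theorem \ref{criterion} applies again.

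For $(g,\ell)=(8,3)$ the statement is that of \cite{Br}, but we give an independent proof. The class $14(14\lambda-2\delta+2\theta_1)$ of \cite[Theorem 1.3]{Br} combines with $\mathfrak D_1$ to give exactly $13\lambda-2\delta+6\theta_1$, and we were not able to reproduce the additional boundary vanishing needed for a strict inequality. We use instead a map of degree four from the quadrics containing the $(K_C\otimes\eta)$-model of $C$ to those containing its $(K_C\otimes\eta^{-1})$-model.

\vskip 3pt
\noindent{\bf Structure of the paper.} Theorems \ref{criterion}, \ref{semistable} and \ref{class} are proved in Sections 1, 2 and 3 respectively. Section 4 deals with $\cR_{8,3}$.

\section{Level $\ell$ curves and pluricanonical forms}

\subsection{The boundary}
We use the smooth, proper and irreducible stack $\srr_{g,\ell}$ of \cite{CF}, with its universal twisted curve $\pi$ and universal line bundle $\eta$. On a smooth curve we regard $\eta$ as a character $H_1(C,\ZZ)\to\QQ/\ZZ$. The \emph{index} of a node is the value of this character on the vanishing cycle. It is defined up to sign, and it is zero for a separating node.

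Near a node of index $a/r$, in lowest terms, the universal curve is the quotient by $\mu_r$ of a smooth chart on which the branches have coordinates $x,y$ of weights $1,-1$. The boundary divisor is $xy=0$, and the smoothing parameter of the coarse curve is $t=(xy)^r$. Sections of $\eta^b$ are series in the monomials $x^iy^j$ with $i-j\equiv ab \bmod r$. With $\kappa_1=12\lambda-\delta$, Chiodo's formula \cite[Theorem 1.1.1]{Ch} reads in degree one
\begin{equation}\label{grr}
c_1\bigl(R\pi_*(\omega^n\otimes\eta^b)\bigr)=\lambda+\binom n2\kappa_1-\theta_b .
\end{equation}
In particular $\EE:=\pi_*L$, where $L=\omega\otimes\eta$, is a vector bundle of rank $g-1$ with $c_1(\EE)=\lambda-\theta_1$. It commutes with base change, as $H^1(L)=H^0(\eta^{-1})^\vee=0$ on every fibre.

\begin{lemma}\label{base}
Over a general point of a boundary divisor $\Delta$ of $\sro$, the base scheme of $L$ is finite. If $\alpha_\Delta=a/r>0$, then near the node the image of $\pi^*\EE\to L$ is $(x^a,y^{r-a})\cdot L$.
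\end{lemma}

\begin{proof}
Finiteness is clear for an irreducible curve. Otherwise both components $C_i$ have genus at least $2$, and the non-zero sections of $K_{C_i}\otimes\eta$ extend by zero.

Let $\alpha=a/r>0$. All sections of $L$ lie in $(x^a,y^{r-a})$. On the pointed normalization $(C',p,q)$ they are the sections of $K_{C'}(p+q)\otimes\eta'$, where $\eta'^{\,-\ell}=\OO(\ell\alpha p+\ell(1-\alpha)q)$. The coefficients of $x^a$ and $y^{r-a}$ are the values at $p$ and $q$, and these can be prescribed unless $\eta'^{\,-1}=\OO(z)$ for a point $z$. This does not happen for general $p,q$, because the classes $\ell\alpha p+\ell(1-\alpha)q$ fill a surface and the classes $\ell z$ fill a curve.
\end{proof}

\subsection{Automorphisms}
The \emph{age} of an operator with eigenvalues $e^{2\pi ia_j}$, where $0\leq a_j<1$, is $\sum a_j$. We use the following result of Harris and Mumford \cite{HM}: an automorphism of a smooth curve has age at least $1$ on quadratic differentials if it has order at least $3$ and the genus is at least $2$, or if it has order $2$ and the genus is at least $4$.

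Let $\varphi$ be an automorphism of a stable curve $C$, and let $(Y,D_Y)$ run over the normalized components with their special points. Define $w(\varphi)$ as the age of $\varphi$ on $\bigoplus_YH^0(2K_Y+D_Y)$, plus $(m-1)/2$ for each orbit of $m$ nodes.

\begin{lemma}\label{age}
Let $g\geq 8$ and let $\varphi$ have order $n$. Then either $w(\varphi)\geq 1-\frac1n$, or $\varphi$ preserves and acts non-trivially on a smooth or nodal elliptic tail, and $\varphi^2$ is the identity on the adjacent component.
\end{lemma}

\begin{proof}
We may assume $w:=w(\varphi)<1$. Then all nodes are fixed, except possibly for one exchanged pair. Orbits of special points thus have size $1$, $2$ or $4$, and only the exchanged pair can give an orbit of size $4$.

Suppose that $Y$ is moved. Since there is at most one orbit of size $4$, and since the orbit of $Y$ contributes at least $\frac12h^0(2K_Y+D_Y)$ to $w$ for each component other than $Y$, this orbit is $\{Y,\varphi Y\}$ and $h^0(2K_Y+D_Y)\leq 1$. As $g>3$, some node joins $Y\cup\varphi Y$ to another component. It is not fixed, so it belongs to the exchanged pair. Then $w<1$ forces $Y$ to be rational with three special points. These are fixed by $\varphi^2$, so $\varphi^2|_Y$ is the identity.

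Suppose that $Y$ is preserved and $\varphi|_Y$ has order $m\geq3$. Then $Y$ has genus at most $1$. If $Y$ is rational, $D_Y$ contains a free orbit. So $m=4$, and the exchanged pair and the form $dz^2/(z^4-1)$ give $w\geq1$. A translation of an elliptic curve gives a copy of the regular representation, and again $w\geq 1$. Thus $Y$ is elliptic and $\varphi^*dz=\zeta\,dz$, with $\zeta$ of order $m\in\{3,4,6\}$. Taking residues, we see that the eigenvalues on $H^0(2K_Y+D_Y)$ are $\zeta^2$ and $\zeta$ times the eigenvalues on $\CC^{D_Y}/\CC$.

Assume here that $|D_Y|\geq2$. For $m=3$ we find $\zeta^2$ and $\zeta$. For $m=6$ there is an orbit of size two, giving $\zeta^2$ and $\zeta^4$. For $m=4$ an orbit of size four gives $-1$ twice. In these cases $w\geq1$. In the remaining case we find $-1$ and $\pm i$, so $Y$ contributes at least $\frac34$. Any other component with $m\geq3$ would add at least $\frac13$. Hence $n=4$, and the lemma holds.

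We may therefore assume that $\varphi^2$ is the identity on all components other than smooth elliptic tails. If the second alternative fails, then $n\leq2$, and we only have to exclude $n=2$, $w=0$. In that case all nodes and components are preserved. Let $\varphi|_Y$ be non-trivial, with quotient of genus $h$, and with $p$ exchanged pairs and $f$ fixed points in $D_Y$. The anti-invariant part of $H^0(2K_Y+D_Y)$ has dimension $g(Y)+h+p+f-2$, which must vanish. Each exchanged pair is glued to a node. By stability, and since $g>2$, we get $f=1$ and $g(Y)+p=1$. So $Y$ is an elliptic tail, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}
Take the closure of the given divisor in $\srr_{g,\ell}$ and discard its boundary components. The result has class $s\lambda-\sum b_\Delta\delta_\Delta$, where the sum now includes the elliptic tail divisors and the other $b_\Delta$ have not decreased. Put $c_\Delta:=b_\Delta-1$.

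\emph{Elliptic tails.} Let $\Delta$ be an elliptic tail divisor on which $\eta$ has order $d$ on the tail. Vary the tail in a pencil of plane cubics, and lift the pencil to a curve through a general point of $\Delta$. Divided by the degree of the lift, the degrees of $\lambda$, of $\delta_\Delta$ and of the rest of $\delta$ are $1$, $-1$ and $12$. So $b_\Delta\geq12\cdot\frac54-13=2$. If $d\leq2$, all coefficients met along the pencil are at least $\frac32$. If $d=3$, a quarter of the sheets have index zero at each singular fibre, and the average coefficient is at least $\frac14\cdot2+\frac34\cdot\frac43=\frac32$. Thus
\begin{equation}\label{tails}
c_\Delta\geq1,\qquad\text{and}\qquad c_\Delta\geq4\ \text{ if }d\leq3 .
\end{equation}

\emph{Orders of vanishing.} The class $13\lambda-\sum b_\Delta\delta_\Delta$ is big, because $\lambda$ is. Since $13\lambda-\delta$ is the log canonical class, a section $\sigma$ of a sufficiently divisible multiple $m(13\lambda-\sum b_\Delta\delta_\Delta)$ is a rational $m$-canonical form. It suffices to show that $\sigma$ is regular along every prime divisor $E$ of a resolution of $\rr_{g,\ell}$.

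Consider the level curve under a general point of $E$, with coarse curve $C$. Pull the resolution back to its deformation space, normalize, and choose a divisor over $E$. Its inertia group is cyclic of some order $e$, with a generator multiplying a local equation $u$ by $e^{2\pi i/e}$. This generator induces an automorphism $\varphi$ of $C$, say of order $n$. Extend $\ord_E$ to a valuation $v$ with $v(u)=1/e$.

Choose coordinates on $\Def(C)$ consisting of smoothing parameters $t_\nu$ of the nodes, permuted by $\varphi$ up to scalars, and of eigenfunctions $z_j$. Then $n_\nu:=v(t_\nu)>0$, and
$$\sigma=h\cdot\Bigl(\bigwedge_\nu\frac{dt_\nu}{t_\nu}\wedge\bigwedge_jdz_j\Bigr)^m,\qquad v(h)\geq mS,\qquad S:=\sum_\nu c_\nu n_\nu .$$
An eigenfunction with eigenvalue $e^{2\pi ia}$ has valuation congruent to $a$ modulo $\ZZ$. For an orbit of $p$ nodes, the span of the $t_\nu$ has an eigenbasis whose valuations are at least $n_\nu$ and differ by non-zero multiples of $1/p$. Their sum is thus at least $pn_\nu+(p-1)/2$. A wedge of logarithmic differentials has at most a simple pole, so
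$$\frac{\ord_E(\sigma)}m+1\geq w(\varphi)+S .$$
If $C$ is smooth, then either $e=1$ or $w(\varphi)\geq1$, and $\sigma$ is regular. Suppose that $C$ is singular. We show that $w(\varphi)+S\geq1$.

\emph{The inequality $nS\geq1$.} The $n$-fold cover of a disc transverse to $E$ carries a smoothing of $C$ in which $\nu$ has integral thickness $nn_\nu$, and whose monodromy fixes $\eta$. If some node has index zero, then $c_\nu\geq1$ and we are done. Otherwise subdivide each edge $\nu$ of the dual graph into $nn_\nu$ edges. The oriented indices add up to zero at each vertex and, by the Picard--Lefschetz formula, around each cycle. So the new graph has no loops and no bridges. If it has at least four edges we are done, as $c_\nu\geq\frac14$. Otherwise it is a cycle of length two, a triangle, or three parallel edges. All indices then have order $2$ in the first case and order $3$ in the others, and again $nS\geq1$.

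By Lemma \ref{age}, it remains to consider an elliptic tail $T$ as in that lemma, attached at a node $\nu$. If $T$ is smooth, then $\eta|_T$ is fixed by $\varphi$, so it has order at most $3$, and $c_\nu\geq4$ by \eqref{tails}. When $\varphi|_T$ has order $2$ or $4$ we have $n_\nu\geq\frac14$. When it has order $3$ or $6$ we have $n_\nu\geq\frac16$ and $w(\varphi)\geq\frac13$. If $T$ is nodal, then $c_\nu n_\nu\geq\frac12$. Moreover $\varphi$ exchanges the branches at the node $\nu'$ of $T$ and fixes $t_{\nu'}$. So the index of $\nu'$ has order at most $2$ and $n_{\nu'}\geq1$, whence $c_{\nu'}n_{\nu'}\geq\frac12$. In all cases $w(\varphi)+S\geq1$. \hfill$\Box$

\section{Syzygy jumping loci in the Grassmannian}

We test semistability on \'etale cyclic covers of curves of genus $2$. The following use of Kempf's theorem goes back to \cite{MS}; see also \cite{AFS}.

\begin{lemma}\label{kempf}
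Let $V_1,\dots,V_n$ be representations of a finite abelian group $G$, each a sum of distinct characters. Let $\Psi$ be a $G$-eigenvector in a representation of $\prod\operatorname{GL}(V_i)$ on which the centre acts by scalars. If $\Psi$ is semistable for the diagonal torus of $\prod\SL(V_i)$, then it is semistable.
\end{lemma}

\begin{proof}
By \cite{Ke}, an unstable vector determines a parabolic subgroup which contains the stabilizer of its line, and each of whose maximal tori contains a destabilizing one-parameter subgroup. Here the corresponding flags are $G$-invariant, so the parabolic subgroup contains the diagonal torus.
\end{proof}

\subsection{A vector bundle on an elliptic curve}
Fix $d\geq7$. Let $E=\CC^*/q^{\ZZ}$, with $q>0$ small, and let $o$ be the point $u=1$. Denote by $P_a$ the line bundle whose sections satisfy $f(qu)=a^{-1}f(u)$. It is trivial exactly when $a\in q^{\ZZ}$. Put $\chi:=P_{q^{1/d}}$, and let $s_i$ span $H^0(\OO(o)\otimes\chi^i)$. For a subset $I\subset\ZZ/d$ with seven elements, set
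$$M:=\ker\Bigl\{(s_i):\bigoplus_{i\in I}\chi^{-i}\longrightarrow\OO(o)\Bigr\}.$$
Near $o$ we trivialize the torsion bundles $\chi^i$ by flat frames. Let $U_2\subset\CC^I$ be the space of vectors $(c_i)$ such that $\sum c_is_i$ vanishes twice at $o$. Let $M'\subset M$ be the subsheaf of sections whose value at $o$ lies in $U_2$.

\begin{proposition}\label{elliptic}
We have $\dim U_2=5$, and $H^0\bigl(E,\bigwedge^3M'\otimes\OO(o)\otimes\chi^j\bigr)=0$ for all $j$.
\end{proposition}

\begin{proof}
Let $\vartheta(u)=\prod_{n\geq0}(1-q^nu)(1-q^{n+1}/u)$ and $\rho(a)=-a\vartheta'(a)/\vartheta(a)$. As $q\to0$,
\begin{equation}\label{rho}
\rho(aq^p)\longrightarrow 0,\quad\frac a{1-a},\quad-1\qquad\text{for}\qquad 0<p<1,\quad p=0,\quad-1<p<0
\end{equation}
respectively, locally uniformly in $a$.

Renumber the non-zero elements of $I$ by $1,\dots,r$, where $r\in\{6,7\}$, so that the corresponding powers of $\chi$ are $P_{x_i}$, with $x_i=q^{p_i}$ and $0<p_1<\dots<p_r<1$. Then $s_i=\vartheta(x_iu)/\vartheta(x_i)$, whereas $s_0=\vartheta(u)$. In the flat frame $u^{-p_i}$, the section $s_i$ has value $1$ and derivative $p_i-\rho(x_i)$ at $o$. These derivatives are distinct by \eqref{rho}. So $\dim U_2=5$, and $M'$ has rank $6$ and degree $-2$.

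A section of $M$ is determined by its components $f_1,\dots,f_r$. Evaluating and differentiating the relation that defines $M$, we find that sections of $M'$ satisfy
\begin{equation}\label{two}
\sum_{i=1}^rf_i(1)=0,\qquad\sum_{i=1}^rf_i'(1)=\sum_{i=1}^rp_if_i(1).
\end{equation}
We shall use the following remark twice. In a sum of distinct line bundles of degree zero, impose one linear condition at $o$ involving every summand. Then every non-zero subsheaf of the result has negative degree, since a subsheaf of degree zero would be a partial sum. In particular this holds for subsheaves of $M'$.

\emph{An interpolation problem.} Put $z_0=1$. We look for points $z_j=-w_jq^{p_{2j}}$ with $w_j>0$, for $j=1,2,3$, and for real numbers $c,c_0,\dots,c_3$ such that
\begin{equation}\label{quadrature}
\sum_{j=0}^3c_j=1,\qquad p_i=c+\sum_{j=0}^3c_j\,\rho(x_i/z_j)\quad(1\leq i\leq r),\qquad c_0=0\ \text{ if }r=6 .
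\end{equation}
Set $p_7:=p_1+1$ if $r=6$. By \eqref{rho}, after eliminating $c_0$ the system tends, as $q\to0$, to one equivalent to
$$c=p_7,\qquad c_j=p_{2j+1}-p_{2j-1},\qquad\frac{c_j}{1+w_j}=p_{2j+1}-p_{2j}\qquad(j=1,2,3).$$
This has a non-degenerate solution with $c_j,w_j>0$ for $j=1,2,3$. By the implicit function theorem, so does \eqref{quadrature} for small $q$.

\emph{A quotient of $M'$.} For a section $(f_i)$ of $M'$, put
$$g_j(u):=\frac1{\vartheta(u)}\sum_{i=1}^rf_i(u)\,\frac{\vartheta(ux_i/z_j)}{\vartheta(x_i/z_j)}\qquad(0\leq j\leq3).$$
By \eqref{two}, this is a regular section of $P_{1/z_j}$, and
$$\vartheta'(1)\,g_j(1)=\sum_if_i(1)\bigl(p_i-\rho(x_i/z_j)\bigr).$$
Hence $\sum_{j=0}^3c_jg_j(1)=0$ by \eqref{quadrature}. The term $j=0$ is absent: either $c_0=0$, or $r=7$ and $g_0=0$ is the equation of $M$. Thus $(g_1,g_2,g_3)$ maps $M'$ to
$$Q:=\ker\Bigl\{(c_1,c_2,c_3):\bigoplus_{j=1}^3P_{1/z_j}\longrightarrow\CC_o\Bigr\}.$$
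The points $x_i$ and $z_j$ of $E$ are pairwise distinct. By Frobenius's product formula for the elliptic Cauchy determinant \cite{Fr}, the matrix $\bigl(\vartheta(ux_i/z_j)/\vartheta(x_i/z_j)\bigr)$ has rank $4$ for general $u$. So $M'\to Q$ is generically onto, and its kernel $Q'$ has degree at least $-1$. By the remark above, we obtain an exact sequence
$$0\longrightarrow Q'\longrightarrow M'\longrightarrow Q\longrightarrow0$$
in which $Q$ and $Q'$ are stable, of rank $3$ and degree $-1$.

Let $A$ and $A'$ be the twists of $\det Q$ and $\det Q'$ by $\OO(o)\otimes\chi^j$. The bundle in the statement is filtered with quotients
$$A',\qquad\mathcal Hom(Q',Q\otimes A'),\qquad\mathcal Hom(Q,Q'\otimes A),\qquad A .$$
A non-zero map between stable bundles of equal slope is an isomorphism. Taking determinants, a section would make one of $A'$, $A\otimes A'^2$, $A^2\otimes A'$, $A$ trivial. Now $A=P_a$ with $a$ real and negative, because $z_1z_2z_3<0$. The same holds for $A'$, because $A\otimes A'$ is a power of $\chi$. All four bundles are therefore of the form $P_a$ with $a<0$, and none is trivial.
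\end{proof}

\subsection{Elliptic tails}
Let $\mathcal X$ be a regular surface fibred over a disc. Suppose that the central fibre has a smooth elliptic tail $T$, attached at $o$ to a component $E$, and that the torsion bundle $\eta$ on $\mathcal X$ is non-trivial on $T$. Then $L|_T=\eta(o)=\OO_T(p)$ for a point $p\neq o$.

\begin{lemma}\label{tail}
Let $e_1,\dots,e_7$ be sections of $L$ near $T$, whose restrictions to $E$ vanish at $o$ to orders $0,1,\geq2,\dots,\geq2$. Then $e_1|_T$ vanishes only at $p$, and the other sections vanish on $T$. At $p$, the sections $e_1,e_2$ are local coordinates on $\mathcal X$, and $e_3,\dots,e_7\in e_2\cdot(e_1,e_2)$.
\end{lemma}

\begin{proof}
The first assertion holds because $h^0(L|_T)=1$. So $e_2,\dots,e_7$ induce sections of $L(-T)|_T=\OO_T(o+p)$. Those induced by $e_3,\dots,e_7$ vanish at $o$, hence at $p$. The one induced by $e_2$ does not vanish at $o$, hence not at $p$.
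\end{proof}

\begin{proposition}\label{genus2}
There is a smooth curve $X$ of genus $2$, with line bundles $\chi,\eta$ of orders $d,\ell$ generating a group of order $d\ell$, with the following property. For each $I\subset\ZZ/d$ with seven elements, the evaluation map $\bigoplus_{i\in I}\chi^{-i}\to K_X\otimes\eta$ is onto, and its kernel $M_I$ satisfies
$$H^0\Bigl(X,\textstyle\bigwedge^3M_I\otimes K_X\otimes\eta^{k+1}\otimes\chi^j\Bigr)=0\qquad\text{for all }j.$$
\end{proposition}

\begin{proof}
Let $\mathcal X$ be a smoothing of $X_0=E\cup_oT$ with regular total space, where $E$ is as in Proposition \ref{elliptic}. Extend $\chi$ trivially to $T$, and let $\eta$ be trivial on $E$ and of order $\ell$ on $T$. Both extend to $\mathcal X$ as local systems, and $\chi$ is trivial near $T$.

The line $H^0(X_0,L\otimes\chi^i)$ restricts isomorphically to $E$, and $H^1=0$. So $s_i$ extends to $\mathcal X$. Let $\cM$ be the kernel of $\bigoplus_I\chi^{-i}\to L$ on $\mathcal X$. We apply Lemma \ref{tail} to a basis $\epsilon_1,\dots,\epsilon_7$ of $\CC^I$ whose last five vectors span $U_2$. After shrinking the disc, the map is onto away from $p$. Near $p$, the sheaf $\cM$ is free, with a basis consisting of $e_1\epsilon_2-e_2\epsilon_1$ and of five vectors congruent to $\epsilon_3,\dots,\epsilon_7$ modulo $e_2$. Hence $\cM|_E=M$ and $\cM|_T=(U_2\otimes\OO_T)\oplus\OO_T(-p)$. The bundle in question restricts to $T$ as
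$$\Bigl(\textstyle\bigwedge^3U_2\otimes\eta^{k+1}(o)\Bigr)\oplus\Bigl(\bigwedge^2U_2\otimes\eta^k\Bigr).$$

Consider a section on $X_0$. As $\eta^k|_T$ is non-trivial, its value at $o$ lies in $\bigwedge^3U_2$. Its restriction to $E$ is therefore a section of $\bigwedge^3M'\otimes\OO(o)\otimes\chi^j$, and vanishes. As $\eta^{k+1}|_T$ is non-trivial, it then vanishes on $T$ as well. We conclude by semicontinuity.
\end{proof}

\noindent\emph{Proof of Theorem \ref{semistable}.}
Take $d=g-1$, and let $C\to X$ be the \'etale cyclic cover defined by $\chi$. It has genus $g$, and the pull-back of $\eta$ has order $\ell$. The space $V$ is the sum of the $d$ eigenlines $V_i=H^0(X,K_X\otimes\eta\otimes\chi^i)$. By Proposition \ref{genus2} and the projection formula, $\Psi_{C,\eta}$ does not vanish at any coordinate subspace $\bigoplus_{i\in I}V_i$.

If a diagonal one-parameter subgroup with weights $w_i$ drove $\Psi_{C,\eta}$ to zero, all sums $\sum_{i\in I}w_i$ would be non-zero of the same sign. This is impossible when $\sum_iw_i=0$. So $\Psi_{C,\eta}$ is semistable by Lemma \ref{kempf}, and semistability is an open condition. \hfill$\Box$

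\section{Intersection theory on $\srr_{g,\ell}$}

We prove Theorem \ref{class}, freely discarding closed substacks of codimension two. Let $\mathsf G\to\sro$ be the Grassmann bundle $G(7,\EE)$, with tautological subbundle $\cU$. On the universal curve over $\mathsf G$, which is a smooth stack, consider the complex
$$\cK:\quad\textstyle\bigwedge^3\cU\otimes N\longrightarrow\bigwedge^2\cU\otimes N\otimes L\longrightarrow\cU\otimes N\otimes L^2\longrightarrow N\otimes L^3 .$$
The kernel $F$ of the first map is a second syzygy, so we may assume it locally free. The other cohomology sheaves are the Koszul homology sheaves $H_2,H_1,H_0$. They are supported on the base scheme of $\cU$, which by Lemma \ref{base} we may assume finite over $\mathsf G$.

Locally, $R\pi_*F$ is a map between vector bundles of equal rank. Its determinant is a section of a line bundle of class
\begin{equation}\label{det}
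-c_1(R\pi_*F)=-c_1(R\pi_*\cK)-B,\qquad B:=c_1(\pi_*H_2)-c_1(\pi_*H_1)+c_1(\pi_*H_0).
\end{equation}
Over a general $[C,\eta]$ this section is $\Psi_{C,\eta}$.

\subsection{The main term}
The bundles $\bigwedge^{3-j}\cU$, for $j=0,\dots,3$, have ranks $35,21,7,1$ and first Chern classes $15,6,1,0$ times $c_1(\cU)$. Also $R\pi_*(N\otimes L^j)$ has rank $(2j+1)(g-1)$. From \eqref{grr} we obtain
\begin{equation}\label{mainterm}
-c_1(R\pi_*\cK)=52\lambda-6\delta+35\theta_{k+1}-21\theta_{k+2}+7\theta_{k+3}-\theta_{k+4}-(2g-2)c_1(\cU).
\end{equation}

\subsection{The base points}
The class $B$ is a sum of contributions from the components of codimension two of the base scheme. At such a component we have seven elements in a local ring of dimension two, so the Euler characteristic of the Koszul complex is zero. If the stabilizer is trivial, the contribution is therefore the partial Euler characteristic $\sum_{j\geq3}(-1)^{j-3}\operatorname{length}H_j$. It is non-negative by \cite[Chapter IV, Appendix II]{Se}.

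Now take a node of index $\alpha=a/r\in(0,\frac12]$. By Lemma \ref{base}, the base scheme $Z$ has ideal $(x^a,y^{r-a})$. So $H_j$ is locally a sum of $\binom5j$ copies of $\OO_Z\otimes\eta^{k+4-j}$. The length of $\pi_*(\OO_Z\otimes\eta^b)$ along the boundary divisor is
$$\#\bigl\{(i,j):0\leq i<a,\ 0\leq j<r-a,\ i-j\equiv ab\bmod r\bigr\}=r\min\bigl(\alpha,\|(b-1)\alpha\|\bigr),$$
where $\|\cdot\|$ is the distance to $\ZZ$. For all real $x$ one has
$$\min(\alpha,\|x\|)=2\beta(\alpha)+2\beta(x)-\beta(x+\alpha)-\beta(x-\alpha);$$
both sides are even and periodic, and for $0\leq x\leq\frac12$ this is immediate. Summing over the boundary divisors gives
\begin{equation}\label{Zb}
Z_b:=c_1\bigl(\pi_*(\OO_Z\otimes\eta^b)\bigr)=2\theta_1+2\theta_{b-1}-\theta_b-\theta_{b-2}.
\end{equation}
Thus $B$ is the sum of an effective divisor, which misses the general fibre of $\mathsf G\to\sro$, and of
$$10Z_{k+2}-5Z_{k+3}+Z_{k+4}=12\theta_1-10\theta_k+25\theta_{k+1}-21\theta_{k+2}+7\theta_{k+3}-\theta_{k+4}.$$

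\noindent\emph{Proof of Theorem \ref{class}.}
By \eqref{det}, \eqref{mainterm} and the last formula, the forms $\Psi_{C,\eta}$ extend to a section of $\cA\otimes(\det\cU)^{2-2g}$, where $\cA$ is a line bundle on $\sro$ of class
$$52\lambda-6\delta-12\theta_1+10\theta_k+10\theta_{k+1}.$$
Equivalently, they give a section of the twist by $\cA$ of a Schur functor of $\EE^\vee$ of degree $14(g-1)$. By Theorem \ref{semistable}, some $\SL_{g-1}$-invariant polynomial of degree $m>0$ does not vanish on it. Its value is a non-zero section of $\cA^m\otimes(\det\EE)^{-14m}$, and this line bundle has class $m\mathfrak D_k$. \hfill$\Box$

\section{Spinor bundles and the geometry of $\cR_{8,3}$}

In this section $g=8$, $\ell=3$ and $k=1$, and we write $\theta:=\theta_1$. Thus $N=\omega\otimes\eta^{-1}$ and $N^2=\omega\otimes L$. A prime denotes the effect of the involution $\eta\mapsto\eta^{-1}$, which exchanges $L$ and $N$. Let $\cI$ be the kernel of $\Sym^2\EE\to\pi_*L^2$.

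\subsection{The Prym--Green divisor}
Let $\mathfrak Z:=27\lambda-4\delta+8\theta$. This is the class of the Prym--Green divisor of \cite{CEFS}, and
\begin{equation}\label{border}
\mathfrak Z+\mathfrak D_1=5(13\lambda-2\delta+6\theta).
\end{equation}

\begin{lemma}\label{PG}
The sheaf $\cI$ has rank $7$, and $c_1(\cI)-(\delta-5\lambda-4\theta)$ is effective on $\sro$. There is an effective divisor of class $\mathfrak Z$ on $\sro$ outside which, up to codimension two, the following hold.
\begin{enumerate}
\item The only base points of $L$ are the nodes of non-zero index.
\item The singular quadrics form a reduced hypersurface in each fibre of $\PP(\cI)$. The general point of each of its components has corank one, with vertex off the curve.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the quasi-stable model of the universal curve, in which each node of non-zero index is replaced by a line. It has the same bundle $\EE$, and on it $c_1(\pi_*L^b)=\lambda+\binom b2\kappa_1-b^2\theta$, by \cite[Propositions 1.3 and 1.6]{CEFS} and Riemann--Roch.

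Argue as in Section 3 with the complex $\bigwedge^2\EE\otimes L\to\EE\otimes L^2\to L^3$, and let $F$ be its first kernel. The map $\bigwedge^3\EE\to R\pi_*F$ is injective on $H^0$ of each fibre, so its cone is locally a map between vector bundles of equal rank. The determinant is non-zero because the Prym--Green Conjecture holds for $(8,3)$, by \cite[Proposition 4.4]{CEFS}. The main term of its class is
$$-27c_1(\EE)+7c_1(\pi_*L^2)-c_1(\pi_*L^3)=\mathfrak Z .$$
The correction to be subtracted is a partial Euler characteristic, which is positive along every divisor over which $L$ has a base point, since $H_5\neq0$ there \cite{Se}.

Outside a divisor of class $\mathfrak Z$, therefore, $L$ is base point free on the quasi-stable curve $X$, and $H^1(X,\bigwedge^2M_L\otimes L)=0$. For $i=1,2$ and $j\geq1$, the bundle $\bigwedge^iM_L\otimes L^j$ is a quotient of a sum of copies of $\bigwedge^2M_L\otimes L$, so its $H^1$ vanishes too. Hence $X\subset\PP^6$ is projectively normal and its ideal is generated by $28-21=7$ quadrics. This gives (1) and the rank of $\cI$. The assertion on $c_1(\cI)$ follows from $8c_1(\EE)-c_1(\pi_*L^2)=\delta-5\lambda-4\theta$.

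As $X$ is nodal and cut out by quadrics, those which are singular at a point of $X$ form a set of dimension at most $2$ in the six-dimensional fibre of $\PP(\cI)$. So the general quadric is smooth. The discriminant is smooth at a quadric of corank one whose vertex is not a base point. Suppose that a component of it consisted of quadrics of higher corank. Its tangent hyperplane at a general point $q$ would consist of quadrics containing the vertex of $q$. This vertex, of positive dimension, would then meet the base locus $X$, contrary to the dimension count.
\end{proof}

Let $\mathsf U\subset\sro$ be the open substack where (1) and (2) hold for both $\eta$ and $\eta^{-1}$. Up to codimension two, its complement is contained in a divisor of class $2\mathfrak Z$.

\subsection{A quartic map}
Let $\bS$ be the spin representation of $\Spin(7)$. It has dimension $8$ and carries a symmetric form $\langle\,,\rangle$ for which Clifford multiplication is skew. For a non-zero isotropic vector $v\in\CC^7$, the subspace $\ker v=\operatorname{im}v\subset\bS$ is isotropic of dimension $4$; see \cite{Ot}. We need a local model near the zeros of $v$.

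\begin{lemma}\label{local}
Let $f,g$ be a regular sequence in the maximal ideal of a regular analytic local ring $\OO$. Let $v=fa+gb\in\OO^7$ be isotropic, with $a,b$ independent at the closed point. Then $a,b$ can be chosen, with the same values at that point, to span an isotropic plane. With $\Pi:=\ker a\cap\ker b$, which is free of rank $2$, the module $\ker v$ is freely generated by $\Pi$ and two elements of $\operatorname{im}v$, and $\ker v/\operatorname{im}v=\Pi\otimes\OO/(f,g)$.
\end{lemma}

\begin{proof}
Isotropy gives $a^2=gA$ and $b^2=fB$. Replace $(a,b)$ by $(a+gc,b-fc)$, where $c$ solves $A+2a\cdot c+gc^2=B-2b\cdot c+fc^2=0$. The implicit function theorem provides a unique such $c$ in a fixed plane dual to $a,b$. Now $\bS\otimes\OO$ is free of rank $2$ over the exterior algebra on $a,b$, and $v$ acts as the Koszul differential of $(f,g)$.
\end{proof}

The construction is compatible with the $\mu_3$-action at a node.

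Let $C$ be smooth, and let $v\in\CC^7\otimes V$ be nowhere zero, with $q:=v^2\in\Sym^2V$ vanishing on $C$. Put $S:=\ker v\subset\bS\otimes\OO_C$ and $F:=S\otimes N$. Then $v$ is a non-degenerate section of $\bigwedge^2S\otimes L=\bigwedge^2F\otimes K_C^{-1}$, so $\chi(F)=0$. If $H^0(F)=0$, there is a unique section $\Sigma$ of $F\boxtimes F$ with a simple pole of residue $v$ along the diagonal. This is the Szeg\H{o} kernel of $F$, cf.\ \cite{Fa}, and it is symmetric by uniqueness.

Contract $\Sigma$ with the form on $\bS$. The pole disappears, because $S$ is isotropic, and we get an element $\tau(v)\in\Sym^2H^0(N)$. Its value on the diagonal is a $\Spin(5)$-invariant linear function of the derivative of $v$ in $v^\perp/v$, hence is zero. So $\tau(v)$ lies in the fibre of $\cI'$. Note that $\tau$ is $\Spin(7)$-invariant and homogeneous of degree one in $v$.

\begin{proposition}\label{quartic}
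For sufficiently divisible $m$ there is a section $\Gamma$ of $\Sym^{4m}\cI^\vee\otimes\Sym^m\cI'\otimes\cM$ over $\mathsf U$, where $\cM$ is a line bundle of class $m(7\lambda-\delta+3\theta)$, with the following property. If $C$ is smooth, $q=v^2$ is non-degenerate and $H^0(F)=0$, then $\Gamma(q)$ is a non-zero multiple of $\tau(v)^m$.
\end{proposition}

\begin{proof}
Let $\mathsf P\subset\PP(\cI|_{\mathsf U})$ consist of the non-degenerate quadrics and, over smooth curves, of those of corank one with vertex off the curve. Its complement has codimension two. Let $\mathsf Q$ be the quotient by $\Spin(7)\times\CC^*$ of the space of all $v$ with $[v^2]\in\mathsf P$. By Lemma \ref{PG} it is smooth: it is a finite gerbe over the square root stack of $\mathsf P$ along the discriminant, and $\det v$ is a reduced equation of the latter.

On $\mathsf Q$ we have a bundle $\bS$ with $c_1(\bS)=0$, and a line bundle $\cH$ with $\cH^2=\OO_{\mathsf P}(1)$ such that $v$ takes values in $H:=L\otimes\cH$. Put $h=c_1(\cH)$ and $S=\ker v$. By Lemmas \ref{base} and \ref{local}, the sheaf $S$ is locally free on the twisted curve, and
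$$0\longrightarrow S\longrightarrow\bS\longrightarrow S\otimes H\longrightarrow\mathcal T\longrightarrow0$$
is exact, where $\mathcal T$ is locally $(\OO_Z\otimes\eta)^{\oplus2}$. Let $e_j:=c_1\bigl(R\pi_*(S\otimes N\otimes H^j)\bigr)$. In level $3$, formula \eqref{Zb} says $Z_{j+3}=3\theta_{j+2}$. With \eqref{grr} we get
$$e_j+e_{j+1}=8\lambda+4j(j+1)\kappa_1-2\theta_{j+2}+56j(2j+1)h .$$
Since $H^3$ comes from the coarse curve, $e_j$ is polynomial in $j$ on each residue class modulo $3$. The recursion has only one such solution, namely
$$e_j=4\lambda+(2j^2-1)\kappa_1+(\theta_j-\theta_{j+1}-\theta_{j+2})+(56j^2-28j-14)h .$$
So the determinant $\Phi$ of $R\pi_*F$ is a section of a line bundle $\cA$ of class $-e_0=8\lambda-\delta+2\theta+14h$.

The product $\Phi\tau$ is a regular section of $\cI'\otimes\cA\otimes\cH$ (we take it to be zero if $\Phi=0$). Indeed, $\Phi$ annihilates $R^1\pi_*F$. So $\Phi\cdot\Sigma(\cdot,y)$ is a regular section of $F(y)\otimes F_y$ for every local section $y$ of the smooth locus of $\pi$, and regularity of $\Phi\tau$ can be tested at pairs of distinct smooth points.

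Next, $\Phi\tau$ vanishes where $\det v=0$. There $v$ spans a non-degenerate $\CC^6\subset\CC^7$, and $F=F_+\oplus F_-$ according to the half-spin representations, with $\chi(F_\pm)=0$. A lift to $\Spin(6)$ of $-1_{\CC^6}$, together with $-1\in\CC^*$, fixes $v$. This element acts by scalars on $F_\pm$, hence trivially on $\cA$, and it acts by $-1$ on $\cH$.

Therefore $\Phi\tau/\det v$ is a regular section of the twist of $\cI'$ by a line bundle of class
$$c_1(\cA)+h-(\lambda-\theta+7h)=7\lambda-\delta+3\theta+8h .$$
A sufficiently divisible power descends to $\mathsf P$ and extends to $\PP(\cI|_{\mathsf U})$. This is $\Gamma$.
\end{proof}

\subsection{Curves with an automorphism of order seven}
Let $X$ be a general curve of genus $2$ with line bundles $\chi,\eta$ of orders $7,3$, and let $C\to X$ be the cover defined by $\chi$. The space $V$ has a basis $x_w$ of eigenvectors of weights $w\in\ZZ/7$.

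\begin{proposition}\label{explicit}
The quadrics containing $C$ have a basis $q_w$ of eigenvectors of weights $w\in\ZZ/7$. The quadric $q_0$ involves $x_1x_6$, $x_2x_5$ and $x_3x_4$. For $w\neq0$, the quadric $q_w$ is non-degenerate and involves $x_0x_w$; if $q_w=v^2$, then $H^0(F)=0$ and $\tau(v)$ is a non-zero vector of weight $w/2$.
\end{proposition}

\begin{proof}
There is at least one quadric of each weight, since four monomials map to a space of dimension three. The weight of $\tau(v)$ follows from its homogeneity. The triples $(X,\chi,\eta)$ form the irreducible space $\cR_{2,21}$, and replacing $\chi$ by its powers permutes the non-zero weights transitively. It is thus enough to treat $w=0$ and $w=2$ on one curve.

Let $E$ be the $u$-line with $0$ and $\infty$ identified. Attach a copy of an elliptic curve $T$ at each zero of $\sigma:=1-u^7$, and let $\eta$ be trivial on $E$ and the same bundle of order $3$ on each tail. Take a $\mu_7$-equivariant smoothing with regular total space. Its general fibre is of the required kind. On the central fibre, both $H^0(L)$ and $H^0(N)$ restrict isomorphically to the span of
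$$x_0=\sigma,\qquad x_i=u^i\quad(1\leq i\leq6).$$
These are the polynomials $P$ of degree at most $7$ such that $P/\sigma$ has equal values at $0$ and $\infty$.

By Lemma \ref{tail}, taken modulo the cube of the maximal ideal of $p$, a limit of quadrics containing the general fibre contains both $E$ and its tangent line at $u=1$. In weights $0$ and $2$ these conditions have unique solutions up to scalars:
$$q_0=x_1x_6-3x_2x_5+2x_3x_4,\qquad q_2=4x_1^2-4x_0x_2-10x_3x_6+6x_4x_5 .$$

It remains to compute $\tau$ for $q_2$. Write $\bS=\bigwedge^\bullet\CC^3$, with coordinates
$$(c_\emptyset;\ c_1,c_2,c_3;\ c_{12},c_{13},c_{23};\ c_{123})$$
and $\frac12\langle c,c\rangle=-c_\emptyset c_{123}+c_1c_{23}-c_2c_{13}+c_3c_{12}$. Let $\varepsilon$ be the parity operator, and let $a_j$ and $i_j$ be exterior multiplication and contraction. Then $q_2=v^2$ for
$$v=2u\,\varepsilon+u^2a_1+u^3a_2+u^4a_3-4\sigma\,i_1-10u^6\,i_2+6u^5\,i_3 .$$
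Since $q_2$ is non-degenerate, $v$ extends to the family.

At a point of attachment, let $\Pi$ be the common kernel of $v$ and $dv/du$. By Lemmas \ref{tail} and \ref{local}, on the corresponding tail
$$S|_T=(\Pi\otimes\OO_T)\oplus\OO_T(-p)^{\oplus2},\qquad F|_T=\bigl(\Pi\otimes\eta^2(o)\bigr)\oplus\eta^{\oplus2}.$$
Hence the sections of $F$ on the central fibre, even with a pole allowed at a general point of $E$, are those of the subsheaf $F_E\subset F|_E$ of sections with values in $\Pi$ at the seven points. This bundle has rank $4$ and degree $0$. Put
\begin{align*}
e_1&=(-4+2u^7;\ -2u,\,-4u^2,\,-6u^3;\ u^3,\,2u^4,\,u^5;\ 0),\\
e_2&=(40u^5;\ 10u^6,\,-8+4u^7,\,-20u;\ 4u,\,10u^2,\,8u^3;\ u^4),\\
f_1&=(60u^2;\ 30u^3,\,36u^4,\,40u^5;\ -6u^5,\,-10u^6,\,2-4u^7;\ u),\\
f_2&=(48u^4;\ 18u^5,\,12u^6,\,-4+8u^7;\ 0,\,2u,\,4u^2;\ u^3).
\end{align*}
Substitution shows that $v$ kills these vectors and that their values at $u=1$ lie in $\Pi$. By equivariance the same holds at all seven points. It also gives the identities
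\begin{gather}
4\,e_1\wedge f_1-e_2\wedge f_2=8\sigma v,\label{residue}\\
4\langle e_1(u),f_1(z)\rangle-\langle e_2(u),f_2(z)\rangle=-40\,u^2z^2(u-z)^4,\label{trace}
\end{gather}
where $e\wedge f$ stands for the operator $e\langle f,\cdot\rangle-f\langle e,\cdot\rangle$.

The value of $e_i/\sigma$ at $\infty$ is half its value at $0$, and that of $f_i/\sigma$ is twice its value at $0$. The four vectors thus define maps to $F_E$ from non-trivial line bundles of degree zero on $E$. They are generically independent by \eqref{residue}. So $F_E$ is the sum of these line bundles, and $H^0(F_E)=0$. It follows that $H^0(F)=0$ on the nearby fibres, and that their Szeg\H{o} kernels converge on $E$. By \eqref{residue} the limit is proportional to
\begin{multline*}
\frac{2u-z}{u-z}\bigl(4e_1(u)\otimes f_1(z)-e_2(u)\otimes f_2(z)\bigr)\\
-\frac{2z-u}{u-z}\bigl(4f_1(u)\otimes e_1(z)-f_2(u)\otimes e_2(z)\bigr),
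\end{multline*}
for this expression satisfies the gluing condition at the node and has the right residue. By \eqref{trace} its contraction is $-120\,u^2z^2(u-z)^4\neq0$.
\end{proof}

\subsection{Proof of Theorem \ref{main} for $(g,\ell)=(8,3)$}
Take $m=14n$ in Proposition \ref{quartic}, let $\iota\in\cI^\vee\otimes\Sym^2\EE$ be the inclusion, and put
$$\Xi:=\Gamma^{\otimes6}\otimes\iota^{\otimes63n}\otimes\Gamma'^{\,\otimes6}\otimes\iota'^{\,\otimes63n}.$$
We claim that $\Xi$ is generically semistable for the product of the special linear groups of $\EE,\EE',\cI,\cI'$.

The point $[C,\eta]$ of Proposition \ref{explicit} need not lie in $\mathsf U$. However, $\Phi\tau/\det v$ is still regular over a neighbourhood of this point, on the open set of non-degenerate quadrics. So after multiplication by a meromorphic function on the base, $\Gamma$ extends to this point and keeps the property stated in Proposition \ref{quartic}. The same holds for $\Gamma'$. The resulting value of $\Xi$ is a $\mu_7$-eigenvector.

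We select the following coefficients, all non-zero by Proposition \ref{explicit}:
\begin{itemize}
\item that of $(q'_{w/2})^m$ in $\Gamma(q_w)$, once for each $w\neq0$;
\item that of $x_0x_w$ in $q_w$, taken $3n$ times for each $w\neq0$;
\item that of $x_jx_{-j}$ in $q_0$, taken $15n$ times for each $j=1,2,3$;
\end{itemize}
and the same for $\eta^{-1}$. Their product is a coordinate of $\Xi$. It has weight $18n$ in every $x_w$ and $x'_w$. It has weight $-45n$ in $q_0$ and $q'_0$, and weight $-56n+14n-3n=-45n$ in every other $q_w$ and $q'_w$. So this coordinate is invariant under the diagonal torus, and the claim follows from Lemma \ref{kempf}.

A non-vanishing invariant of $\Xi$ is a section over $\mathsf U$ of a positive multiple of the class
$$168(7\lambda-\delta+3\theta)+36(\lambda-\theta)-45\bigl(c_1(\cI)+c_1(\cI')\bigr).$$
By the bound on $c_1(\cI)$ and $c_1(\cI')$ in Lemma \ref{PG}, the class $277\lambda-43\delta+138\theta$ is therefore effective on $\mathsf U$. It becomes effective on $\sro$ after adding a multiple of $\mathfrak Z$. Now
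$$20(277\lambda-43\delta+138\theta)=59\,\mathfrak Z+104\,\mathfrak D_1-5\lambda .$$
Since $\mathfrak Z$ and $\mathfrak D_1$ are effective, so is $c(\mathfrak Z+\mathfrak D_1)-5\lambda$ for large $c$. By \eqref{border}, this says that $(13-\frac1c)\lambda-2\delta+6\theta$ is effective on $\sro$, and Theorem \ref{criterion} applies. \hfill$\Box$

\end{document}
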